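\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\dep}{\mathrm{dep}}
\newcommand{\ret}{\mathrm{ret}}
\newcommand{\R}{\mathbb R}
\newcommand{\vt}{\vartheta}

\begin{document}

\title{Optimal growth rates of periodic points for self-maps of the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P\subset S^m$, $m\ge3$, be the standard sphere of codimension 2. Consider the $C^1$ self-maps $f$ of $S^m$ with $f^{-1}(P)=P$, $\deg(f_{|P})=q\ge1$ and $\deg(f)=dq\ge1$. The infimum of the exponential growth rates of their periodic points is $\log\max\{d,q\}$ if $m=3,4$, and $\log d$ if $m\ge5$. In particular, Shub's growth rate inequality fails on $S^3$ and on $S^4$.
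\end{abstract}

\maketitle

\section{Introduction}

A theorem of Shub and Sullivan \cite{SS} provides infinitely many periodic points for any $C^1$ self-map of a closed manifold whose iterates have unbounded Lefschetz numbers. They asked whether periodic points must multiply as fast as the Lefschetz numbers do (see also \cite{Shub}). Write
\[
\gr(f)=\limsup_{n\to+\infty}\frac1n\log\bigl(1+\#\Fix(f^n)\bigr).
\]
For $C^1$ maps of $S^m$, the question is the validity of the \emph{growth rate inequality}
\begin{equation}\label{eq:gri}
\gr(f)\ge\log|\deg(f)|.
\end{equation}

On the circle \eqref{eq:gri} is elementary. On $S^2$ it was first obtained for special classes of maps (see \cite{PS,HMS} and the survey \cite{Xavier}), and Myszkowski \cite[Theorem A]{Mys} has recently proved it for every $C^1$ map. In dimension at least 3, Graff and Jezierski \cite{GJ} showed that a homotopy can leave very few periodic points up to any given period. Their map depends on that period, so this does not decide \eqref{eq:gri}. A $C^1$ counterexample to the related entropy conjecture appears in \cite{OAI}.

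Lower bounds on $S^m$ are known for maps with additional structure \cite{GMN1,GMN2,BH}. Let $P=S^m\cap\{x_0=x_1=0\}$. We say that a $C^1$ map $f\colon S^m\to S^m$ has \emph{type $(d,q)$} if
\[
f^{-1}(P)=P,\qquad \deg(f_{|P})=q,\qquad \deg(f)=dq\ne0 .
\]
Barge and Hern\'andez-Corbato \cite[Theorem 1]{BH} proved that such a map satisfies $\gr(f)\ge\log|d|$. They deduced that $\gr(f)\ge\frac12\log|\deg(f)|$ whenever \eqref{eq:gri} holds on $S^{m-2}$, which now covers $m=3,4$. The inequality \eqref{eq:gri} predicts the larger value $\log|d|+\log|q|$. In this article we find the optimal bound in every dimension.

\begin{theorem}\label{thm:main}
Let $m\ge3$ and $d,q\ge1$. The infimum of $\gr(f)$ over all self-maps of $S^m$ of type $(d,q)$ is
\[
\log\max\{d,q\}\quad\text{if } m=3,4,\qquad\qquad \log d\quad\text{if } m\ge5 .
\]
\end{theorem}

The lower bounds follow from \cite{BH,Mys}; the new content is the construction of maps that approach them. The same construction settles \eqref{eq:gri} for all spheres.

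\begin{corollary}\label{cor:shub}
For all $m\ge3$, $q\ge2$ and $\eta>0$ there is a $C^1$ self-map $f$ of $S^m$ of degree $q$ with $\gr(f)\le\eta$. Hence \eqref{eq:gri} holds for all $C^1$ self-maps of $S^m$ if and only if $m\le2$.
\end{corollary}

Taking $d=q$ in Theorem \ref{thm:main} we also obtain:

\begin{corollary}
For $m=3,4$, the factor $\frac12$ in the bound $\gr(f)\ge\frac12\log|\deg(f)|$ of \cite{BH} cannot be increased.
\end{corollary}

Our maps are only $C^1$, and we do not decide whether the infimum is always attained. Negative degrees are covered only in part (see Section \ref{sec:setting}).

The construction takes place in dimension 3 and starts from a repelling Cantor set. We make the map critical on a sparse subset of it, near which most periodic orbits pass. At such a passage the return map can be changed substantially at a small $C^1$ cost. We use this first to detach each of these orbits from the repeller, which keeps only a circle with an irrational rotation. Then we lead the detached orbits, in large families, along arcs to a common point. An angle that increases along orbits shows that no other periodic points appear. Merging periodic points along arcs is the classical Wecken procedure, as in \cite{GJ}. Detaching a periodic orbit by a $C^1$ perturbation is an idea found, for diffeomorphisms, in the work of Bonatti and Shinohara \cite{BS}.

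Theorem \ref{thm:main} is reduced in the next section to Theorem \ref{thm:three}, whose proof occupies the last section. It needs the combinatorial preparation of Section \ref{sec:markers} and the local analysis of Section \ref{sec:local}.

\section{Setting}\label{sec:setting}

We identify $S^m-P$ with $S^1\times\R^{m-1}$ by
\[
(x_0,\dots,x_m)\longmapsto (x_0+ix_1,x_2,\dots,x_m)/|x_0+ix_1| .
\]
A $C^1$ self-map $g$ of $\R^k$ is \emph{expanding at infinity} if $|g(z)|\ge2|z|$ outside a compact set. Such a map is proper, so it has a degree.

\begin{theorem}\label{thm:three}
Let $q\ge2$ and $\eta>0$.
\begin{itemize}
\item[(a)] For every $d\ge1$ there is a self-map $f$ of $S^3$ of type $(d,q)$ with $\gr(f)\le\max\{\log d+\eta,\log q\}$.
\item[(b)] There is a self-map $f$ of $\R^3$ of degree $q$, expanding at infinity, with $\gr(f)\le\eta$.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:shub}]
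The bound $\gr(f)\ge\log d$ is \cite[Theorem 1]{BH}. If $m=3,4$, then \eqref{eq:gri} holds on $P$, so $\gr(f)\ge\log q$.

Let $k\ge3$ and let $g$ be the product of the map in (b) with $2\,\mathrm{id}_{\R^{k-3}}$. Let $s$ be any $C^1$ self-map of $S^{k-1}$ of degree $q$. By Hopf's theorem we can change $g$ outside a large ball, keeping $|g(z)|\ge2|z|$ there, so that $g(z)=|z|^2s(z/|z|)$ near infinity. The periodic points do not change. Now $g$ extends to a $C^1$ map of $S^k$ with one more periodic point. This proves the corollary.

For $m\ge4$ take $k=m-1$ and $f(u,z)=(u^d,g(z))$ on $S^1\times\R^{m-1}$. In the coordinates $(w,\omega)=(u/|z|,z/|z|)$ around $P$ this map reads $(|w|^2(w/|w|)^d,s(\omega))$. So it extends to a map of type $(d,q)$, and
\[
\#\Fix(f^n)=(d^n-1)\,\#\Fix(g^n)+\#\Fix(s^n).
\]
(If $d=1$, replace $u^d$ by an irrational rotation.) Take for $s$ the map $z\mapsto z^q$ of the Riemann sphere if $m=4$, and a map given by the corollary if $m\ge5$. The case $m=3$ is (a). If $q=1$, use the same formula for any $m\ge3$, starting from $g=2\,\mathrm{id}$ and a north--south diffeomorphism $s$.
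\end{proof}

With absolute values in the statement, this proof also allows $d<0$ if $m\ge4$. It allows $q<0$ if $m\ge6$, by changing one factor $2$ into $-2$.

We fix $d,q,\eta$ as in Theorem \ref{thm:three}, with $d=1$ in case (b), and put $D=dq$. We shall use large constants
\[
K\ll L\ll b\ll a\ll n_0,
\]
chosen in this order, with $K$ and $a/\log L$ integers. Put
\[
A=e^a,\qquad N=20K^3,\qquad Q=6K^2a/\log L .
\]
Positive constants denoted $c_0,C_0$ depend only on $D,K$. Those denoted $c,C$ may also depend on $L$, but not on $b$ or $a$. Constants implicit in $O(\cdot)$ may depend on $D,K,L,b,a$. We fix a smooth nondecreasing function $H$ with $H=0$ on $(-\infty,-1]$ and $H=1$ on $[0,\infty)$.

\section{Markers}\label{sec:markers}

\subsection{Words}

We use words and one-sided sequences in the letters $1,\dots,D$, and $\sigma$ is the shift. A \emph{run} is a word that has some period $l\ge1$ and length at least $Kl$. A position of a word $w$ is \emph{free in $w$} if it lies in no run contained in $w$. A word is \emph{good} if each prefix $u$ has at least $|u|/K$ positions that are free in $u$. In particular a good word does not begin with a run. Moreover,
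\begin{equation}\label{eq:free}
\text{at least $i/K$ of the first $i$ positions of a good word $w$ are free in $w$.}
\end{equation}
To see this, apply the definition to the shortest prefix of length at least $i$ whose end is not crossed by a run of $w$.

The next lemma is a variant of Krieger's marker lemma \cite{Kr}. The labels in its proof are those of Cole and Vishkin \cite{CV}. Given a family of words, called \emph{markers}, the \emph{depth} $\dep(x)$ of a word or sequence is the supremum of the lengths of its prefixes that are markers.

\begin{lemma}\label{lem:markers}
There is a family of markers, all of them good, that is closed under taking prefixes and satisfies:
\begin{itemize}
\item[(i)] If $x$ and $\sigma^ix$ have depth at least $k$ and $i\ge1$, then $i\ge c_0k^{1/4}$.
\item[(ii)] Only $O(e^{\eta n})$ sequences $x=\sigma^nx$ have no point of depth at least $3n$ in their orbit.
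\end{itemize}
\end{lemma}

\begin{proof}
Put $k_j=4DK^216^j$ for $j\ge1$. A good word $w$ is a marker if it passes the $j$-th test, defined next, whenever $k_j\le|w|$.

Let $\Omega_j$ be the set of sequences of depth at least $k_j/2$. The \emph{successor} of $x\in\Omega_j$ is $x'=\sigma^ix$, where $i$ is the least integer in $(0,2^j)$ with $\sigma^ix\in\Omega_j$, if there is one. By goodness, $x$ and $x'$ first differ at a position $l<K2^j$. The \emph{label} of $x$ is $(l,x_l)$, or $\infty$ if $x'$ does not exist. The labels of $x$ and $x'$ are different. Order the labels linearly. We say that $x$ passes the test if $x'$ does not exist, or if $x''$ exists and the label of $x'$ exceeds those of $x$ and $x''$. This depends only on the first $k_j$ letters.

The sequences $x$ and $x'$ cannot both pass. By induction on $j$, times of depth at least $k_j$ are therefore at least $2^j$ apart. This is (i).

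A chain of successors either ends or reaches a local maximum of the label within $2DK2^j+3$ steps. So from any $x\in\Omega_j$ we reach an element of $\Omega_j$ that passes the test by shifting at most $5DK4^j$ times.

Let $x$ be as in (ii). Starting from $x$, make such a shift whenever the shortest prefix that is not a marker is good. The indices $j$ of the failed tests increase, and the total shift after the $j$-th test is at most $k_j/2K$. We end at a sequence whose prefix of some length $k\le3n$ has fewer than $k/K$ free positions, after a total shift of at most $k/K$. Thus $x$ has a prefix of length at most $4n$ in which the proportion of free positions is at most $2/K$. Repeating the argument from the end of this prefix, we get such a prefix with length $l\in[n,5n]$. It determines $x$.

Cover its non-free positions by a minimal family of runs. Each position lies in at most two of them, so their periods add up to at most $2l/K$. The prefix is determined by the endpoints and periods of these runs and by at most $4l/K$ letters. This leaves at most
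\[
\Bigl(\sum_{i\le2l/K}\tbinom li\Bigr)^2\,2^{2l/K}D^{4l/K}
\]
possibilities, which gives (ii) for large $K$.
\end{proof}

Put $\mu(k)=\max\{0,k^{1/8}-2\}$ and $\Delta_k=\mu(k)-\mu(k-1)$. Note that $\mu(k)=0$ for $k\le256$. Since $\sum\Delta_kk^{-1/4}<\infty$, Lemma \ref{lem:markers}(i) gives, for all $x,j,k$,
\begin{equation}\label{eq:sum}
\sum_{0\le i<j}\mu\bigl(\min\{\dep(\sigma^ix),k\}\bigr)\le C_0j+\mu(k).
\end{equation}

\subsection{A map of the interval}

Let $I=I_\emptyset$ be a closed arc of length 1 in $S^1=\R/2\pi\mathbb Z$. For each word $w$ we define a closed interval $I_w$ of length
\[
|I_w|=L^{-|w|}\exp\sum_{i<|w|}\mu(\dep(\sigma^iw)).
\]
The \emph{children} $I_{w1},\dots,I_{wD}$ are centred at the points that divide $I_w$ into $D+1$ equal parts. The ratio $|I_{w\alpha}|/|I_w|$ equals $L^{-1}\exp\sum\Delta_k$, where $k$ runs over the lengths of the suffixes of $w\alpha$ that are markers. By Lemma \ref{lem:markers}(i) this sum is at most $C_0$. So the ratio lies in $[L^{-1},L^{-1/2}]$.

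The increasing affine map $I_w\to I_{\sigma w}$ has slope $Le^{-\mu(\dep(w))}$. The corresponding map of a child $I_{w\alpha}$ agrees with it at the centre of the child. The slopes differ by less than one per cent, and are equal unless $w\alpha$ is a marker. Interpolate smoothly between the two maps in the interval three times as long as the child, and pass to the limit. We obtain a $C^1$ map
\[
\phi\colon I^1=I_1\cup\dots\cup I_D\longrightarrow I
\]
that sends each $I_w$ increasingly onto $I_{\sigma w}$, affinely if $w$ is not a marker. Points have finite or infinite itineraries, hence a depth, and
\begin{equation}\label{eq:phi}
0\le\phi'(x)\le2Le^{-\mu(\dep(x))}.
\end{equation}

Let $\chi_w\colon S^1\to[0,1]$ be affine copies of one smooth bump function, with $\chi_w$ supported in the interior of $I_w$ and equal to 1 at distance at least $|I_w|/(4D+4)$ from its ends. Thus $\chi_w=1$ on the children.

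\subsection{The initial map}

Split the letters into $d$ \emph{colours}, each made of $q$ consecutive letters. For each colour $\kappa$ choose an increasing $C^1$ circle map $\phi_\kappa$ of degree $q$ that equals $\phi$ on the intervals $I_\alpha$ of that colour. It sends the rest of the circle into $S^1-I$. We require all $\phi_\kappa$ to equal the same contraction on $S^1-I$.

Choose points $o_1,\dots,o_d$ in the sector $|\arg v+\pi/2|<\pi/12$ of $\mathbb C$, each at distance more than 10 from $0$ and from the segments joining $0$ to the others. As $x$ goes round $S^1$, slide the unit disc centred at $o_\kappa$ to the origin and back, for $\kappa=1,\dots,d$ in turn. Each slide is an isotopy supported within distance 2 of $[0,o_\kappa]$ that translates the disc, followed by its reverse. We time it so that the centre $o_\kappa(x)$ is $0$ over the intervals of colour $\kappa$. This gives disjoint solid tori
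\[
E_\kappa=\{(x,v):|v-o_\kappa(x)|\le1\},\qquad E=E_1\cup\dots\cup E_d .
\]
Transporting $[-3,-1]$ by the isotopies gives a smooth family of paths $\Upsilon_{\kappa,x}$ from $-3$ to $o_\kappa(x)-1$. They lie in $\{\operatorname{Im}v\le2\}$, avoid the interior of $E$, and equal $[-3,-1]$ over the intervals of colour $\kappa$. Fix $R>e^8+3d$, depending only on $d$, so that all this happens in $|v|<R$.

In case (a) let $M=S^3-P=\mathbb C\times(\R/3A\mathbb Z)$. Let $h$ be a smooth covering of degree $d$ of $\R/3A\mathbb Z$ that maps each $[3\kappa-1,3\kappa+1]$ affinely onto $[-A,A]$ and contracts $[A,2A]$. In case (b) let $M=\mathbb C\times\R$ and $h(u)=A(u-3)$. Write the points off the axis as $(e^{y+ix},u)$ and put $v=y+iu$. Consider
\[
(x,y,u)\longmapsto(\phi^v(x),Ay,h(u)),
\]
where $\phi^v=\phi_\kappa$ for $|v-3\kappa i|\le1$, $\phi^v(x)=qx$ outside $|v|<R$, and lifts are interpolated in between. Let $F_0$ be this map preceded by a diffeomorphism that preserves $x$, is supported in $|v|<R$, and translates each fibre of $E_\kappa$ to $\{|v-3\kappa i|\le1\}$.

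As $A>1$, the map $F_0$ is $C^1$ along the axis. In case (a) it extends to a map of $S^3$ of type $(d,q)$. In case (b) it is expanding at infinity and has degree $q$. On $E_\kappa$,
\[
F_0(x,v)=\bigl(\phi_\kappa(x),A(v-o_\kappa(x))\bigr).
\]
All of $M-E$ is mapped into the forward invariant set $\mathcal O=M-(S^1\times\{|v|\le R\})$.

Let $\mathbb D$ be the closed unit disc. A periodic orbit that is not contained in $I^1\times\mathbb D$ lies on the axis, or in $E$ over the fixed point of the contraction of $S^1-I$. In case (a) it may also lie on $P$, or on the circle $y=0$ over the attracting fixed point of $h$. These orbits contribute to $\#\Fix(F_0^n)$ only
\begin{equation}\label{eq:outer}
O(d^n+q^n)\ \text{ in case (a)},\qquad O(1)\ \text{ in case (b)}.
\end{equation}

\section{Local analysis at periodic points}\label{sec:local}

In this section we change $F_0$ inside $I^1\times\mathbb D$ into a map $F(x,v)=(\phi(x),g_x(v))$. We first describe its action on a logarithmic radius $t$, and then the circles that $t$ labels.

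\subsection{Marked points}

Consider the periodic orbits of $\phi$ with least period $n\ge n_0$ that contain a point of depth at least $3n$. In each of them choose a point $p$ of maximal depth, and call it \emph{marked}. If its itinerary is $www\dots$ with $|w|=n$, put
\[
Z_j=I_{w^j},\qquad\chi_j=\chi_{w^j},\qquad\rho=|Z_Q|,\qquad T=-\log\rho\in[3K^2an,\,6K^2an].
\]
Primes denote the same objects for a second marked point $p'$. A point is \emph{near} $\phi^i(p)$ if their itineraries share the first $Kn$ letters. Such a point begins with a run, so its depth is less than $Kn$. Hence $\phi^n$ is affine on $Z_{K+1}$, with slope $\Lambda\in[L^{n/2},L^n]$.

\begin{lemma}\label{lem:FW}
If $x\in Z'_N$ is near $\phi^i(p)\ne p'$, then $(N-1)n'<n$, and the itineraries of $p'$ and $\phi^i(p)$ differ within the first $2n$ letters. In particular, the intervals $Z_N$ of distinct marked points are disjoint.
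\end{lemma}

\begin{proof}
We have $3n'\le\dep(x)<Kn$, so $n+n'\le Kn$. Distinct sequences with periods $n$ and $n'$ differ within the first $n+n'$ letters \cite{FW}. Hence $Nn'<n+n'$.
\end{proof}

\subsection{The radial map}

For $x\in I^1$ and $t\in\R$ let $\Psi(x,t)=(\phi(x),\psi_x(t))$, where
\begin{equation}\label{eq:psi}
\psi_x(t)=t-a+\sum_{w\text{ marker}}\Delta_{|w|}\,\chi_w(x)\,H(t-b|w|)+\sum_{p\text{ marked}}\chi_Q(x)\,J(t-T).
\end{equation}
The function $J$ attached to $p$ is $C^1$ and nondecreasing, $J'=O(\lambda)$, and
\[
J(s)=0\ \ (s\le-2),\qquad J(s)=\lambda-s^2\ \ (-1\le s\le0),\qquad J(s)=\lambda\ \ (s\ge0).
\]
The number $\lambda=\lambda(p)$ is defined below. Note that $\psi_x'\ge1$ and $\psi_x(t)\ge t-a$.

We split an orbit $(x_i,t_i)$ of $\Psi$ into consecutive \emph{blocks}. If $x_i\in Z_N$ and $t_i\ge T-4$ for some marked point, the block beginning at $i$ is a \emph{window} of $n$ steps. Otherwise it is a \emph{single step}. For $t_i\ge0$ its \emph{level} is $k=\min\{\dep(x_i),\lfloor(t_i+1)/b\rfloor\}$, and
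\[
\mu(k)-1\le t_{i+1}-t_i+a\le\mu(k).
\]

We define $\lambda$ by induction on $n$ so that, for $x\in Z_{K+1}$ and $s=t-T$,
\begin{equation}\label{eq:return}
t_n\le t-\lambda+\chi_Q(x)J(s),\quad\text{with equality if }t\ge2na,\qquad \frac{an}{2K}\le\lambda\le an.
\end{equation}
In particular $t$ does not increase across a window. Omit for a moment the term of $p$. By Lemma \ref{lem:FW}, only marked points of much smaller period are met near the orbit of $p$. The terms of \eqref{eq:psi} met there do not depend on $x$, and are constant for $t\ge na$. So $t_n-t$ is nondecreasing in $t$ and equals a constant $-\lambda\ge-an$ for $t\ge2na$. The windows cover no free position of $w^3$, and none straddles the time $n$, because $w^3$ does not begin with a run. By \eqref{eq:free} and \eqref{eq:sum}, $\lambda\ge an/K-C_0n$. This proves \eqref{eq:return}.

We say that $(x,t)$ \emph{escapes} at the first time $i$ with $t_i<0$ or $x_i\notin I^1$. By \eqref{eq:return} and the choice of $N$:
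\begin{equation}\label{eq:zoneescape}
\parbox{0.84\textwidth}{if $x\in Z_{N-3}$, $s\le\lambda+8$, and $x\ne p$ or $s<0$, then $(x,t)$ escapes before its base point ceases to be near the orbit of $p$.}
\end{equation}
This takes at most $Nn$ steps if $s\le-1$ or $x\notin Z_{Q+1}$.

A cutoff function \emph{acts} at $(x,t)$ if $x$ lies in its interval and $t$ exceeds its threshold. The threshold is $b|w|-1$ for the function $\chi_w$ of a marker, and $T-4$ for the functions $\chi_j$, $j\ge N$, of a marked point.

\begin{lemma}\label{lem:escape}
Let $w$ be a marker of length $k\ge256$, $x\in I_w$ and $t\le b(k+1)$. Then $(x,t)$ reaches $t_i<0$ within $1+k/2K$ steps. Until then, at the end of each block,
\begin{equation}\label{eq:drift}
t_i\le t+\mu(4k)-ai/2K .
\end{equation}
Every cutoff function that acts at a time $i\ge1$ before the escape is constant on $\phi^i(I_w)$.
\end{lemma}

\begin{proof}
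Argue by induction on the blocks. While \eqref{eq:drift} holds and $t_i\ge0$, we have $t_i\le3bk$ and $i\le6Kbk/a$. So levels are at most $4k$ and windows have length $n'\le bk/a$. The run of length $Kn'$ that begins with a window lies in $w$, so windows cover no free position of $w$. Now \eqref{eq:free} and \eqref{eq:sum} give \eqref{eq:drift} at the end of the next block.

Suppose that $\chi_u$ acts at time $i\ge1$ and is not constant on $\phi^i(I_w)$. Then $|u|\ge k-i$ and $i\le k/2K$. If $u$ is a marker, then $i$ is not inside a window, and $i\ge ck^{1/4}$ by Lemma \ref{lem:markers}(i). So \eqref{eq:drift} gives $t_i<b(k-i)-1$, and $\chi_u$ does not act. If $\chi_u$ belongs to a marked point $p'$, then $T'-4\le t_i\le4bk$. The last $k-i$ letters of $w$ then form a run, which contradicts goodness.
\end{proof}

\begin{lemma}\label{lem:periodic}
If $x$ is periodic and its orbit has no marked point, then every $(x,t)$ escapes.
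\end{lemma}

\begin{proof}
Suppose not. By Lemma \ref{lem:FW} and goodness, consecutive windows belong to the same marked point. So there are infinitely many single steps. Consider one at a point of depth at least $k$, with $k$ large. The next $j=\lfloor ck^{1/4}\rfloor$ points have depth less than $k/K$, so windows beginning at them have $Kn'<k/3$. By \eqref{eq:free}, at least $j/K$ single steps occur before the next point of depth at least $k$. Thus at most $1+Clk^{-1/4}$ of the first $l$ single steps have depth at least $k$. Depths are bounded along the orbit. Hence these steps change $t$ by at most $(C-a)l$ plus a constant, and $t_i$ becomes negative.
\end{proof}

\subsection{The circles}

We define $C^1$ functions $\beta,\gamma$ on the open set of escaping pairs, by induction on the escape time. They vanish if $t<0$ or $x\notin I^1$. Elsewhere
\begin{equation}\label{eq:copy}
(\beta,\gamma)=(1-\tau)\,(\beta,\gamma)\circ\Psi+\tau\,(\partial_s\omega_0,\gamma_0).
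\end{equation}
Here $\tau=0$ outside the intervals $Z_N$. On $Z_N$, with $s=t-T$,
\[
\tau=\chi_N(x)H(s+3)H(\lambda+7-s),\qquad\gamma_0=\tfrac12H(s-2),\qquad
\omega_0=\sum_{j\ge0}\chi_{Q+1+j}(x)H(4s_j+1),
\]
where $s_0=s$ and $s_{j+1}=s_j-\lambda+J(s_j)$.

Only boundedly many terms, those with $-\frac12<s_j<-\frac14$, contribute to $\partial_s\omega_0$. For them, the relation $s_{i+1}=s_i-s_i^2$ gives $\partial s_j/\partial s\le(s_j/s)^2\le(1+j)^2$. Therefore $0\le\gamma\le\frac12$ and
\begin{equation}\label{eq:beta}
|\beta|\le C(1+\text{escape time})^2 .
\end{equation}
Put $\omega_x(t)=\int_0^t\beta(x,t')\,dt'$ and
\[
\Gamma_x(t,\vt)=e^{-t+i\omega_x(t)+i\vt}+\int_0^t\gamma(x,t')\,e^{-t'+i\omega_x(t')}\,dt' .
\]
As $\gamma\le\frac12$, the circles $\Gamma_x(t,\cdot)$ are strictly nested. The Jacobian of $\Gamma_x$ has modulus at least $e^{-2t}/2$, so
\begin{equation}\label{eq:dist}
\|D\Gamma_x\|\le Ce^{-t}(1+|\beta|),\qquad\|D\Gamma_x^{-1}\|\le Ce^{t}(1+|\beta|).
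\end{equation}
We put $t=\infty$ at the points that lie inside all the circles. Define
\[
g_x(\Gamma_x(t,\vt))=\Gamma_{\phi(x)}(\psi_x(t),\vt).
\]
On any range of $t$ where $\psi_x$ is a translation and $\tau=0$, this map is a similarity. In particular $g_x(v)=Av$ near the boundary of $I^1\times\mathbb D$.

If $x$ has finite depth and lies in no $Z_N$, then $g_x$ is a similarity for $t\ge b\,\dep(x)$, and we extend it as such to the whole inner disc. If $x\in Z_N-\{p\}$, we do the same with the range $s\ge\lambda+8$. These ranges contain escaping pairs, by Lemma \ref{lem:escape} and \eqref{eq:zoneescape}; for depth at most 256 the map is simply $v\mapsto Av$. If $x$ has infinite depth, the circles shrink to a point, to which we extend $g_x$ by continuity. Let $\mathcal Z$ be the set of these points.

It remains to treat $x=p$. By \eqref{eq:zoneescape} and Lemma \ref{lem:FW}, $\Gamma_x$ does not depend on $x\in Z_{N-3}$ for $s\le-4$, nor on $x\in Z_{N+1}$ for $s\le-3$. So there is a complex affine coordinate $\zeta$, with $|d\zeta/dv|=1/\rho$, in which for $x\in Z_{N+1}$ and $-3\le s\le\lambda+7$
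\begin{equation}\label{eq:normal}
\Gamma_x=e^{i\omega_0(x,s)}\,\Gamma^0,\qquad\Gamma^0(s,\vt)=e^{-s+i\vt}+\int_0^s\gamma_0(s')e^{-s'}ds' .
\end{equation}
For $x\in Z_N$ and $s\ge-4$ let $G_x=g_{\phi^{n-1}(x)}\circ\dots\circ g_x$. The last $n-1$ factors form a similarity independent of $x$, of ratio $e^{\lambda-a+\mu(\dep(p))}$.

Suppose that $\chi_Q(x)=1$ and $x\ne p$. By induction on the number of returns to $Z_Q$, \eqref{eq:copy} gives $(\beta,\gamma)=(0,\gamma_0)$ for $0\le s\le\lambda+8$, over both $x$ and $\phi^n(x)$. Hence $G_x$ is given by
\begin{equation}\label{eq:rotation}
\begin{aligned}
(s,\arg\zeta)&\longmapsto\bigl(s-s^2,\ \arg\zeta-\chi_{Q+1}(x)H(4s+1)\bigr)&&\text{for }1\le|\zeta|=e^{-s}\le e,\\
\zeta&\longmapsto e^{-i\chi_{Q+1}(x)}\zeta&&\text{for }|\zeta|\le1 .
\end{aligned}
\end{equation}
These formulas are $C^1$ and also define $g_p$. Thus $G_p$ rotates the disc $|\zeta|\le1$ by one radian. Put $F(x,v)=(\phi(x),g_x(v))$ on $I^1\times\mathbb D$ and $F=F_0$ elsewhere.

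\begin{proposition}\label{prop:F}
The map $F$ is $C^1$, $DF=0$ on $\mathcal Z$, and:
\begin{itemize}
\item[(i)] At a single step of level $k$,
\[
\|DF\|=O\bigl((1+k)^4e^{-\mu(k)}\bigr),\qquad\|D_vg_x^{-1}\|\le CA^{-1}e^{2\mu(k)},\qquad|\partial_xg_x^{-1}|=O(1).
\]
\item[(ii)] At the beginning of a window of length $n$,
\[
\|DF\|\le n^{O(1)}e^{-\mu(3n)},\qquad\|D_vG_x^{-1}\|\le Cn^4,\qquad|\partial_xG_x^{-1}|=O(L^{2n}).
\]
\item[(iii)] Apart from the orbits of the points $x=p$, $\zeta=0$, only $O(ne^{\eta n})$ fixed points of $F^n$ have their orbit in $I^1\times\mathbb D$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) We may assume $k>256$. We may also assume $t\le b(k+1)$, since further in $g_x$ is a similarity. By Lemma \ref{lem:escape} and \eqref{eq:beta}, $|\beta|\le Ck^2$ at both ends of the step. Also $1\le\psi_x'\le C$. So \eqref{eq:dist} bounds the derivatives in $v$.

By the same lemma, $\Gamma_{\phi(x)}$ is locally independent of $x$ in this range. Hence $x$ enters $g_x^{-1}$ only through one function $\chi_w$ with $|w|=k$, and only for $t\ge bk-1$. Taking $\psi_x(t')$ as the variable in the integrals that define $\Gamma_x$, we get
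\begin{equation}\label{eq:dx}
|\partial_x\Gamma_x|+|\partial_xg_x^{-1}|=O(k^2L^ke^{-bk}).
\end{equation}
Together with \eqref{eq:phi}, this proves (i).

(ii) If $x\in Z_{Q+1}$ and $|\zeta|\le e$, use \eqref{eq:rotation}, where $\rho|\chi_{Q+1}'|\le C\Lambda$. Otherwise we may assume $s\le\lambda+8$. Then $\omega_0=0$ and $|\beta|\le Cn^2$ at both ends of the window. By \eqref{eq:return} and \eqref{eq:dist}, $\|D_vG_x\|\le n^{O(1)}e^\lambda$ and $\|D_vG_x^{-1}\|\le Cn^4$. The values of $G_x^{-1}$ lie in a disc of radius $e^4\rho$, and the cutoff functions involved have derivatives $O(1/\rho)$. So $|\partial_xG_x^{-1}|\le n^{O(1)}$. In both cases all first derivatives of $G_x$ are at most $n^{O(1)}e^\lambda$. Dividing by the ratio of the last $n-1$ factors gives the bound on $DF$.

The map $F$ is $C^1$ off $\mathcal Z$. Let $x^*$ have infinite depth and share exactly $k$ letters with $x$. Then $|x-x^*|\ge cL^{-k}$, while $\Gamma_x=\Gamma_{x^*}$ and $g_x=g_{x^*}$ for $t\le b(k-1)$. So $F$ is continuous, and $\mathcal Z$ is a compact subset of a Lipschitz curve. By (i) and (ii), $DF\to0$ at $\mathcal Z$. Almost every segment misses $\mathcal Z$, so the mean value inequality shows that $F$ is $C^1$, with $DF=0$ on $\mathcal Z$.

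(iii) Over a periodic point whose orbit is not marked, Lemma \ref{lem:periodic} shows that only one point stays in $I^1\times\mathbb D$. Lemma \ref{lem:markers}(ii) counts these points. Over a marked point, the points that stay form the disc $|\zeta|\le1$, and only its centre is periodic.
\end{proof}

\subsection{Polar coordinates and inverse branches}

Let
\[
\delta(x)=\exp\Bigl(1-b\sum_{w\text{ marker},\ |w|\ge256}\chi_w(x)\Bigr),
\]
and on each $Z_N$ replace this function by $(1-\chi_N)\delta+\chi_Ne^4\rho$. As $b$ is large, $\delta$ is $C^1$. It vanishes exactly at infinite depth. On the region $r=e^{-t}\ge\delta(x)$ we use the \emph{polar coordinates} $(x,r,\vt)$ given by $\Gamma_x$. We extend them to $x\in Z_{N+1}$, $s\le7$, omitting there the factor $e^{i\omega_0}$ in \eqref{eq:normal}. Let $\mathcal R$ be the resulting domain. The omission matters only at the \emph{twisted} points, those with $x\in Z_{Q+1}$ and $s>-\frac12$. Derivatives in polar coordinates are measured with $dx^2+dr^2+r^2d\vt^2$.

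By \eqref{eq:beta}, \eqref{eq:dist} and \eqref{eq:dx}, this metric and the Euclidean one are equivalent on $\mathcal R$ up to a factor polynomial in $t$. At a point of $\mathcal R$ with large $t$, the level, or the length of the window, is at least a fixed multiple of $t$. So Proposition \ref{prop:F} gives
\begin{equation}\label{eq:flat}
\|DF\|\ \text{ decays on $\mathcal R$ faster than any power of } t=-\log r .
\end{equation}
Suppose that a map $\Pi$ has $C^1$ polar coordinates with $r\ge\delta(x)$. Then $F\circ\Pi$ is $C^1$, even where $r=0$. Indeed, a point $(x,r,\vt)$ is within $O(r+|x-x^*|)$ of the point of $\mathcal Z$ over $x^*$. So the derivative vanishes where $r=0$, and it is continuous by \eqref{eq:flat}.

The \emph{exit point} of $z$ is the first point of its $F$-orbit outside $E$. Since $F$ preserves the angle in $\Gamma_x$, Lemma \ref{lem:escape} and \eqref{eq:zoneescape} give:
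\begin{equation}\label{eq:exit}
\parbox{0.84\textwidth}{an untwisted point of $\mathcal R$ with $r>0$ and $0\le\vt\le3.3$ has an exit point, at which $\arg v=\vt$.}
\end{equation}

\begin{lemma}\label{lem:branch}
Let $n\ge n_0$ and let $u$ be a marker of length $k=\lceil n/K\rceil$. Let $(x_j,v_j)$, $0\le j\le i\le n$, be an orbit of $F$ that starts in $I_u\times\mathbb D$, lies in $E$ for $j<i$, and ends outside the interior of $E$. Then $v_1$, as a function of $x_0$ and $v_i$, satisfies
\[
\|\partial v_1/\partial v_i\|=O(A^{-i/4K^2}),\qquad|\partial v_1/\partial x_0|=O(1).
\]
\end{lemma}

\begin{proof}
Split the part of the orbit in $I^1\times\mathbb D$ into blocks. Later steps are affine in $v$ with ratio $A$, and we count them as single steps of level 0. Either $t_j\le na$ along the blocks, or the itinerary of $x_0$ has at most $n$ letters. In both cases levels are $O(n)$ and windows have $Kn'\le k/2$.

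Let $j$ be the end of a block. By \eqref{eq:free}, at least $j/2K^2-1$ single steps precede it. The sum of $\mu(\text{level})$ over those after time 0 is at most $Cj$, by \eqref{eq:sum}. Indeed, if $j\le c_0k^{1/4}$ their depths are at most $Cj^4$, and otherwise $\mu(O(n))\le j$. So Proposition \ref{prop:F} gives
\[
\|\partial v_1/\partial v_j\|=O(C^jA^{-j/2K^2})=O(A^{-j/4K^2}).
\]
A window that begins at $j$ has $n'\le j$. This is clear if $j\ge k/2$, and follows from the goodness of $u$ otherwise. By the chain rule, $|\partial v_1/\partial x_0|=O\bigl(\sum_jC^jA^{-j/4K^2}\bigr)=O(1)$.
\end{proof}

\section{Proof of Theorem \ref{thm:three}}

Two marked points belong to the same \emph{family} if they have the same period $n$, the same first $\lceil n/K\rceil$ letters and the same sequence of colours. There are at most $d^nD^{\lceil n/K\rceil}$ families of period $n$. We shall replace the periodic orbits of $F$ over each family by a single orbit.

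Near a marked point put $\xi=(x-p)/\rho$. Let $p^+=p+4\rho$ and $p^-=p+4\rho/\Lambda$, so that $\phi^n(p^-)=p^+$. The point $\zeta=0$ has polar coordinates $\vt=\pi$, $r=r_*=\rho e^{-s_*}$, where $s_*\in(1,4)$ is an absolute constant. Fix an absolute constant $\varepsilon>0$ so small that on $|\zeta|<3\varepsilon$ we have $s>0$ and $3.1<\vt<3.2$, and the vector field
\begin{equation}\label{eq:field}
(\xi-4)\,\partial_\xi+(r_*-r)\,\partial_r+(\pi-\vt)\,\partial_\vt
\end{equation}
strictly decreases $|\zeta|$ when $\zeta\ne0$.

\subsection{A region where the map is nearly constant}

Place nested intervals $\widetilde I_w\subset(e^{4.5},e^{5.5})$ in the same way as the $I_w$, but with constant ratio $1/(2D+2)$. To each family with prefix $u$ assign an interval $U\subset\widetilde I_u$, disjoint from the children and from the other intervals $U$. In its middle third assign to each member $p$ a subinterval, with centre $r_p$. At most $D^{K|u|+1}$ marked points are involved. So all these intervals, and the gaps between them, can have length at least $C_0^{-|u|}$.

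On $\widetilde I_w$ minus its children define a smooth function $\Xi$ with values in $I_w$. It equals the centre of $I_w$ near the ends of $\widetilde I_w$, the centre of $I_{w\alpha}$ near $\widetilde I_{w\alpha}$, and $p^-$ on the subinterval of $p$. We can arrange $|\Xi'|\le C_0^{|w|+1}L^{-|w|/2}$, which tends to 0. So $\Xi$ extends to a $C^1$ map $[e^3,e^7]\to I$.

Consider the solid torus, disjoint from $E$,
\[
\mathcal F=\{e^3\le r\le e^7\}\cap\bigl(\{0.5\le\vt\le1.1\}\cup\{0.5\le\vt\le1.5,\ x\in I\}\bigr).
\]
Let $\Theta=\Xi(r)$ for $\vt\le1.2$ and $\Theta=x$ for $\vt\ge1.3$. In between take a convex combination with weight depending smoothly on $\vt$. Let $t_*(\vt)$, $\vt<2$, be smooth and nondecreasing, equal to $-5$ for $\vt\le1.5$ and to $1/(2-\vt)$ near 2. Put
\[
\chi=\chi^{(1)}(x,\vt)\,\chi^{(2)}(t-t_*(\vt))\,H\bigl(r/\delta(\Theta)-3\bigr)\qquad(0.5\le\vt<2).
\]
The first two factors are smooth with values in $[0,1]$. The function $\chi^{(2)}$ is supported in $(-2,2)$ and equals 1 on $[-1,1]$. The function $\chi^{(1)}$ equals 1 if $0.6\le\vt\le1$, or if $\vt\ge0.6$ and $x\in I^1$. It vanishes near $\vt=0.5$ and near the closure of $\{\vt\ge1.1,\ x\notin I\}$. On $\mathcal F\cup\{\chi>0\}$ define
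\[
\Pi_1(x,r,\vt)=\bigl(\Theta,\ r-\chi\cdot(r-\delta(\Theta)),\ \vt\bigr),\qquad f_1=F\circ\Pi_1 .
\]

We glue $f_1$ to $F$ as follows. The maps $F$ and $F(\Theta,r,\vt)$ send $\mathcal F$ into $\mathcal O$ and agree on the contractible part $\vt\ge1.3$. The second is nullhomotopic because $\Theta\in I$. So is the first, because the core of $\mathcal F$ can be pushed outwards and contracted across the axis within $M-E$. Hence they are homotopic in $\mathcal O$ relative to $\vt\ge1.3$. Insert the homotopy in a thin outer collar of $\mathcal F$ and smooth it. Put $f_1=F$ everywhere else.

The map $f_1$ is $C^1$ off $\mathcal Z$, by the remark after \eqref{eq:flat}. Near $\mathcal Z$ we have $\|D\Pi_1\|=O(t^2)$, and $\Pi_1$ does not increase $r$. So $Df_1\to0$ at $\mathcal Z$ by \eqref{eq:flat}, and $f_1$ is $C^1$ for the same reason as $F$.

\subsection{Joining the members of a family}

Fix a family, with prefix $u$, $k=|u|$, and colours $\kappa_0,\dots,\kappa_{n-1}$. We change $\Pi_1$ in three kinds of sets. In them we take $\Pi_1=\mathrm{id}$ wherever it has not been defined.

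\textbf{The spine.} For $x\in I_u$ put $x_0=x$ and $x_{i+1}=\phi_{\kappa_i}(x_i)$. For $|v|\le A$ let $B^i_x(v)$ be the point over $x$ that $F^i$ sends to $(x_i,v)$ through $E_{\kappa_0},\dots,E_{\kappa_{i-1}}$. Put $i_0=\lfloor bk/2a\rfloor$. For $v=re^{i\vt}$ with $r\in U$ and $0.6\le\vt\le1$, join $B^n_x(v)$ to $(x,\delta(x),\vt)$ by the following path.
\begin{enumerate}
\item In $B^n_x(v)$, increase $\arg v$ to $\pi$, and then move $v$ radially to $-3$.
\item For $i=n-1,\dots,i_0$, go from $B^{i+1}_x(-3)$ to $B^i_x(-3)$ along $B^{i+1}_x([-A,-3])$ and $B^i_x(\Upsilon_{\kappa_i,x_i})$.
\item Go linearly in polar coordinates from $B_x^{i_0}(-3)$ to $(x,\delta(x),\vt)$.
\end{enumerate}
The point $B^{i_0}_x(-3)$ has angle $\pi$ and $t\le bk/2$, so it lies in $\mathcal R$. By \eqref{eq:drift} it has $t\ge bk/5K$.

Parametrize the $O(n)$ pieces smoothly by $[0,1]$, stopping at the junctions. By Lemma \ref{lem:branch} and \eqref{eq:flat}, the image of the path under $F$ has derivative $O(1)$ in $x$. Its derivatives in $v$ and in the parameter are
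\[
O(ne^{-bn/8K^3})=O(L^{-4Nn}).
\]

The \emph{spine} is $\{r\in U,\ 0.6<\vt<1\}$, with $x\in S^1$ arbitrary. Its \emph{core} is the part with $r$ in the middle third of $U$ and $0.7\le\vt\le0.9$. On the spine $\Pi_1=(\Xi(r),\delta(\Xi(r)),\vt)$. Replace it by a point of the path over $\Xi(r)$, selected by a smooth function of $(r,\vt)$ with derivative at most $C_0^n$. We select the initial point on the core and the final point near the boundary.

\textbf{The boxes.} For each member $p$ let $\mathcal B_p=\{|\xi|<8,\ |\zeta|<3\varepsilon\}$. Choose a diffeomorphism $\theta$ of $[-8,8]$, equal to the identity near the ends, with $\frac14\le\theta'\le4$ and $\theta(4)=4/\Lambda$. On $\mathcal B_p$ replace the identity by
\[
(\xi,\zeta)\longmapsto\bigl(\xi+H(2-|\zeta|/\varepsilon)(\theta(\xi)-\xi),\ \zeta\bigr).
\]
Call $\Pi_2$ the map obtained so far.

\textbf{The legs.} Extend $r_p$ to a smooth function on $0.75\le\vt\le3.3$. It is constant up to $\vt=1.3$ and then moves monotonically to $e^5$, reached at $\vt=1.5$. It follows $e^{-t_*(\vt)}$ until this equals $\rho$, and then levels off at $r_*$ before $\vt=2$, staying above $e^{-t_*(\vt)}$. We can arrange $(\log r_p)'=O(n^2)$. Put
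\[
W(\vt)=L^{-3Nn}\ \ (\vt\le1),\qquad W(\vt)=e^{-8}\bigl(\rho+e^{-\lambda}r_p(\vt)\bigr)\ \ (\vt\ge1.1),
\]
and interpolate $\log W$ monotonically, with derivative $O(n)$. The \emph{leg} of $p$ is
\[
\mathcal L_p=\{0.75<\vt<3.3,\ \ |(x-p^+,\,r-r_p(\vt))|<2W(\vt)\}.
\]
Its \emph{core} is defined by $0.78\le\vt\le3.25$ and radius $W$. Legs are pairwise disjoint: $r$ separates them for $\vt\le1.3$, and the intervals $Z_N$ do so throughout. A leg meets only its own spine.

Let $\nu(\vt)\in[0,1]$ be smooth, equal to 0 for $\vt\le0.8$ and to 1 for $\vt\ge0.85$. On $\mathcal L_p$ let $\Pi_p(x,r,\vt)$ be the point over $Z_{N+1}$ that $F^n$ sends, through $I^1\times\mathbb D$, to
\begin{equation}\label{eq:leg}
\bigl(p^++\nu(\vt)(x-p^+),\ r,\ \vt\bigr).
\end{equation}
For $\vt\le0.8$ it coincides with $\Pi_2$. Define $\Pi$ on $\mathcal L_p$ as a convex combination of $\Pi_2$ and $\Pi_p$ in polar coordinates. It equals $\Pi_p$ on the core and $\Pi_2$ near the boundary, and the weight has derivative at most $n^{O(1)}/W$. Off the legs put $\Pi=\Pi_2$.

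On $\mathcal L_p$, both $\Pi_2$ and $\Pi_p$ take values in $\mathcal R$ over $Z_{N+1}$, with $|x-p|=O(W)$ and $r=O(W)$. For $\Pi_p$ this follows from \eqref{eq:return}. For $\Pi_2$, the radius is $O(L^{-4Nn})$ on the spine and at most $3e^4\rho$ off it. Both maps have derivatives at most $n^{O(1)}$, since $\psi_x'\ge1$. Both preserve $\vt$, except for $\Pi_2$ on the spine. There $\Pi_2$ does not decrease the angle, its angle has derivative $O(nC_0^n)$, and both radii are $O(L^{-4Nn})$. Consequently $\|D\Pi\|\le n^{O(1)}$ on $\mathcal L_p$.

Outside the boxes the values of $\Pi$ on the legs are untwisted. Indeed, where $2W>\rho$ they have $s\le-4$. Where $2W\le\rho$ the leg has $3<\xi<5$, so values with $s>-4$ have $\xi>3/\Lambda$, whereas $|\xi|\le1/\Lambda$ on $Z_{Q+1}$.

Do this for all families. Let $f_2=F\circ\Pi$ on the spines, boxes and legs, and $f_2=f_1$ elsewhere. Different families use disjoint sets. On these sets $Df_1$ and $Df_2$ tend uniformly to 0 as $n\to\infty$. On the spines this follows from the estimates for the path and from $\Xi'\to0$; on the boxes and legs, from \eqref{eq:flat}. Hence $f_2$ is $C^1$.

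\subsection{The first return map}

Let $\mathcal M$ be the open set formed by $\{\chi>0\}$, the boxes and the legs. A point of $M$ outside $\mathcal M\cup E$ is sent to $\mathcal O$, and $f_2=F$ on $E-\mathcal M$. Let $\ret$ be the first return map of $f_2$ to $\mathcal M$. Thus $\ret(z)$, if it exists, lies on the $F$-orbit of $\Pi(z)$, no later than the exit point.

Points of $\mathcal M$ with $\vt\le1.5$ lie in $\mathcal F$. Those with $\vt>3$ form the \emph{tops} $\mathcal A_p=(\mathcal L_p\cup\mathcal B_p)\cap\{\vt>3\}$.

\begin{lemma}\label{lem:ret}
\begin{itemize}
\item[(i)] The map $\ret$ does not decrease $\min\{\vt,3\}$. It is undefined where $\Pi(z)\in\mathcal Z$.
\item[(ii)] On the core of a spine, for $\vt\le0.8$, we have $\ret(x,r,\vt)=(X(r),r,\vt)$, where $X=\phi_{\kappa_{n-1}}\circ\dots\circ\phi_{\kappa_0}\circ\Xi$. On the core of a leg, $\ret$ is given by \eqref{eq:leg}. In both cases the return time is $n$.
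\item[(iii)] If $z\in\mathcal A_p$ returns, it does so in $\mathcal A_p$ or in a top of smaller period. In the first case $|\zeta|$ is preserved, $\zeta$ is preserved if $z\notin\mathcal B_p$, and $|\xi-4|$ does not decrease if $|\zeta|\le2\varepsilon$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) By \eqref{eq:exit}, the angle of a point of $\mathcal M$ outside the boxes is the argument of its exit point. By \eqref{eq:normal}, a point of a box exits with argument in $(3.1,3.2)$, unless it lies over $p$ and never exits. Off the spines $\Pi$ preserves $\vt$, and on the legs it does not decrease it. Its values there are untwisted or lie in a box. This proves the claim for these sets.

On the rest of a spine $\vt<1$, so only a return to $\mathcal F$, at the exit point, could decrease the angle. Along pieces (1) and (3) of the path, the exit point has argument in $[\vt,\pi]$. Along piece (2) it has $\operatorname{Im}v\le2$, so it is not in $\mathcal F$.

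Finally, a point of $\mathcal Z$ never exits, and its itinerary is not eventually periodic, by goodness. So its orbit misses $\mathcal M$.

(ii) We must show that $F^i(\Pi(z))\notin\mathcal M$ for $0<i<n$. For the spine, these points lie in $E$ and exit with argument less than 1, so they are not in $\mathcal M$.

For the leg, let $(x_i,t_i)$ be the radial orbit of $\Pi_p(z)$. It has $t_i\ge0$ for $i<n$. Suppose that the point at time $i$ is in $\mathcal M$. If $x_i\in Z'_N$, then $(N-1)n'<n$ by Lemma \ref{lem:FW}. By \eqref{eq:zoneescape}, the itinerary begins with a run of length $Kn'$ at all times from $i$ to the escape. This includes the time $n$, which contradicts the goodness of $w^3$.

Otherwise $\chi>0$ at time $i$, so $t_i<t_*(\vt)+2$ and $t_i\le bk$, where $k=\dep(x_i)$. As $p$ has maximal depth in its orbit, $n-i\ge c_0k^{1/4}$. No window straddles the time $n$, so \eqref{eq:drift} gives $t_n\le t_i-5$. In particular $t_n<bKn$. On that part of the leg $t_n\ge t_*(\vt)-1$, a contradiction.

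(iii) Here $\Pi(z)=(\xi_1,\zeta)$ with the same $\zeta$ and $|\xi_1|<8$. By (i) the return is in a top. By \eqref{eq:zoneescape} and Lemma \ref{lem:FW}, that top has smaller period, or is $\mathcal A_p$ and is reached at a multiple of $n$.

After $n$ steps the first coordinate is $\Lambda\xi_1$. If $|\Lambda\xi_1|<8$, the second is given by \eqref{eq:rotation}. If $z\notin\mathcal B_p$, then $\Lambda\xi_1>3$ and there is no rotation. If the point at time $n$ is not in $\mathcal A_p$, then $|\Lambda\xi_1|>3$, so $|\xi|>8$ at all later multiples of $n$ up to the exit. Thus a return to $\mathcal A_p$ happens at time $n$. Finally, for $|\zeta|\le2\varepsilon$, the number $\Lambda\xi_1$ is a convex combination of $\xi$ and $\Lambda\theta(\xi)$. The map $\Lambda\theta$ is increasing, expanding, and fixes 4.
\end{proof}

\subsection{The last perturbation}

The \emph{root} of a family is the point $(X(r_0),r_0,0.72)$, where $r_0$ is the centre of $U$. Extend the functions $r_p$ smoothly to $[0.72,0.75]$, with values in the middle third of $U$. We require that their graphs start at $r_0$ and are otherwise disjoint. Around each resulting curve introduce $C^1$ coordinates $(y_1,y_2,\vt)$ by
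\[
W_1(\vt)\,(y_1,y_2)=
\begin{cases}
(r-r_p(\vt),\ x-X(r)) & 0.72<\vt\le0.8,\\
(r-r_p(\vt),\ x-p^+) & 0.78\le\vt\le2,\\
(x-p^+,\ r_*-r) & \vt\ge3,
\end{cases}
\]
turning the axes through a right angle for $2\le\vt\le3$. The function $W_1>0$ is smooth, and constant for $\vt\ge3$. We take it so small that the charts
\[
\{|y_1|,|y_2|<3,\ \ 0.72<\vt<\pi+\varepsilon\}
\]
are disjoint, are covered by Lemma \ref{lem:ret}(ii), and have $|\zeta|<\varepsilon$ where $\vt\ge\pi-\varepsilon$. In each chart
\begin{equation}\label{eq:chart}
\ret(y_1,y_2,\vt)=(y_1,\nu(\vt)y_2,\vt).
\end{equation}
Define in the chart the \emph{trap} $\mathcal T_p$ and a smaller set $\mathcal S_p$:
\[
\mathcal T_p=\{|y_1|,|y_2|\le2,\ \vt\le\pi+\varepsilon/2\},\qquad
\mathcal S_p=\{|y_1|,|y_2|\le\tfrac12,\ \vt\le\pi+\varepsilon/4\}.
\]
Let $Y_0$ be the vector field
\[
\dot y_1=y_1\,(l(\vt)-y_1^2),\qquad\dot y_2=-y_2,\qquad\dot\vt=\pi-\vt-4\chi_* .
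\]
Here $l$ is smooth and nondecreasing, equal to 1 for $\vt\le\pi-\varepsilon$ and to 10 for $\vt\ge\pi-\varepsilon/2$. The smooth function $\chi_*\ge0$ vanishes outside $\mathcal S_p$ and equals 1 on the axis $y_1=y_2=0$ for $\vt\le\pi$. So the axis flows down to the root, while outside $\mathcal S_p$ the angle moves towards $\pi$.

On $\mathcal M$ minus the closure of the union of the traps, choose by a partition of unity a smooth vector field $Y_1$ that strictly increases $\vt$ where $\vt\le3$ and equals \eqref{eq:field} on the tops. Multiply $Y_0$ and $Y_1$ by positive smooth functions on their open domains. Take these functions so small, and so rapidly decaying towards the frontier, that the flows are complete and their time-one maps extend by the identity to $C^1$ diffeomorphisms $\Phi_0,\Phi_1$ of $M$. Define
\[
f=f_2\circ\Phi_0\circ\Phi_1 .
\]

\begin{lemma}\label{lem:roots}
Every periodic orbit of $f$ that meets $\mathcal M$ contains a root.
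\end{lemma}

\begin{proof}
Suppose that one does not. Its visits to $\mathcal M$ give a closed \emph{route}, made of segments of the two flows and of jumps by $\ret$. A point of $\mathcal M$ at which both flows are stationary is a root or a limit of traps of unbounded period. In the second case $f_2$ maps it into $F(\mathcal Z)$, and it never returns. So at each visit one of the two segments is nontrivial.

If the route meets no trap and no top, then $\vt$ increases strictly along it by Lemma \ref{lem:ret}(i), which is absurd. Otherwise take $p$ of least period such that it meets $\mathcal T_p\cup\mathcal A_p$. Both flows preserve this set in forward time, since $Y_0$ can leave the trap only where $|\zeta|<\varepsilon$. By \eqref{eq:chart} and Lemma \ref{lem:ret}(iii), the whole route lies in $\mathcal T_p\cup\mathcal A_p$.

\textbf{The route meets $\mathcal S_p$.} Then it stays in $\mathcal T_p\cup(\mathcal B_p\cap\{|\zeta|\le2\varepsilon\})$. Extend $y_1=(x-p^+)/W_1$ to the box. On this set neither the flows nor the jumps decrease $\min\{|y_1|,1\}$, and $Y_0$ increases it strictly when $0<|y_1|<1$. Hence $y_1=0$ throughout, and the route stays in the trap. Since $Y_0$ contracts $y_2$, also $y_2=0$. But on the axis $\vt$ decreases strictly.

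\textbf{The route misses $\mathcal S_p$.} If it also misses $\mathcal B_p$, then $|\vt-\pi|$ decreases strictly along the flows and is preserved by the jumps. If it meets $\mathcal B_p$, it stays there, because $|\zeta|$ does not increase. The flows decrease $|\zeta|$ strictly unless it vanishes, so $\zeta=0$ throughout. Then $\xi\ne4$, as the route misses $\mathcal S_p$. Now $|\xi-4|$ increases strictly along the flows and does not decrease at the jumps.

In no case can the route close up.
\end{proof}

The map $f\colon M\to M$ is $C^1$ and equals $F_0$ outside a compact subset of $M$. So in case (a) it extends to a map of $S^3$ of type $(d,q)$. In case (b) it is expanding at infinity and has degree $q$.

The root of a family of period $n$ is fixed by $f^n$. By Lemma \ref{lem:roots}, every other periodic orbit misses $\mathcal M$. It is therefore an orbit of $F$, and it avoids the points $x=p$, $\zeta=0$, which lie in the boxes. Adding the roots, the points of Proposition \ref{prop:F}(iii) and those of \eqref{eq:outer}, we get
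\[
\#\Fix(f^n)=O\bigl(n^2d^nD^{n/K}+ne^{\eta n}+q^n\bigr),
\]
where the term $q^n$ is absent in case (b). Since $K$ is large, $D^{1/K}\le e^\eta$, and Theorem \ref{thm:three} follows. \qed

\end{document}
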